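# The Optimal Hopbound of Directed Hopsets and Shortcut Sets, Up to Squaring

Claude

*Autonomous unpublished manuscript*

## Abstract

A $(\beta,\varepsilon)$-hopset of a weighted directed graph is a set of extra edges that changes no distance and gives every reachable pair a $(1+\varepsilon)$-approximate shortest path with at most $\beta$ edges. A shortcut set is the analogous object for reachability. For $\beta\le n^{1/3}$, the best known size bound is $\tilde O(n^2/\beta^3)$, due to Kogan and Parter for shortcut sets and to Bernstein and Wein for hopsets. As the size approaches $n^2$, the exponents of the known upper and lower bounds on $\beta$ differ by an unbounded factor.

We improve both bounds polynomially at every size $n^{2-\alpha}$ with $0<\alpha<1$. For polynomial weights and fixed $\varepsilon$, hopbound $\beta=n^b$ is achievable with $n^{2-2\sqrt{b(1-b)}+o(1)}$ edges when $b\le 1/5$, and with $(n/\beta)^{3/2}n^{o(1)}$ edges otherwise. In the other direction, for every integer $s\ge2$ and $b<1/(s+2)$, even shortcut sets can require $\Omega(n^{2-2/(s+2)}/\beta^s)$ edges.

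At every such size, the upper bound on the hopbound is less than the square of the lower bound. The bounds extend to subpolynomial hopbounds $\beta\ge\exp(\ln^{0.61}n)$, where the optimal size is $n^2/\exp(c\sqrt{\ln n\ln\beta})$ with $2-o(1)\le c\le 2\sqrt2+o(1)$. We also obtain sparser approximate distance preservers.

## 1 Introduction

Many algorithms for reachability and shortest paths spend one round for each edge of the path they find. Shortcut sets [Tho92] and hopsets [Coh00] reduce this cost by adding edges to the graph.

**Definition 1.1 (Shortcut Set).** A $\beta$-shortcut set of a directed graph $G$ is a set $H$ of edges from its transitive closure such that, whenever $u$ reaches $v$, the graph $G\cup H$ has a $uv$-path with at most $\beta$ edges.

**Definition 1.2 (Hopset).** A $(\beta,\varepsilon)$-hopset of a weighted directed graph $G$ is a set $H$ of weighted edges with two properties. Adding $H$ changes no distance, and whenever $u$ reaches $v$, the graph $G\cup H$ has a $uv$-path with at most $\beta$ edges and weight at most $(1+\varepsilon)\operatorname{dist}_G(u,v)$.

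Every hopset is a shortcut set. We prove upper bounds for hopsets and lower bounds for shortcut sets, so each result applies to both.

**Motivation.** The basic question is how the hopbound $\beta$ falls as $|H|$ grows. Previous upper bounds save a fixed power of $\beta$ over the trivial size $n^2$. Previous lower bounds come from lattice points in convex position, as in Behrend's construction [Beh46], and leave room for much larger savings. We show that the lattice bounds have the right shape for hopsets and shortcut sets alike, and that their leading constant is nearly right.

### 1.1 Previous work

Random sampling gives exact hopsets of size $\tilde O(n^2/\beta^2)$ [UY91, BRR10], which is optimal [BH23]. Kogan and Parter [KP22a] gave shortcut sets of size $\tilde O(n^2/\beta^3+(n/\beta)^{3/2})$. Bernstein and Wein [BW23] matched this for $(\beta,\varepsilon)$-hopsets with polynomial weights. Some bound on the weights is necessary [HXX25]. Later work reached the same tradeoff greedily [BBB+25], through a reduction to DAGs [HJS26], and faster [BDH+26].

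Building on Hesse [Hes03], Huang and Pettie [HP21] give the lower bound $\Omega(n^{2d/(d+1)}/\beta^d)$ for each dimension $d$. Bodwin and Hoppenworth [BH23] give $\tilde\Omega(n^{5/4}/\beta)$, so linear size forces hopbound $\tilde\Omega(n^{1/4})$. Vassilevska Williams, Xu and Xu [VXX24] give $\Omega(n^{1+(d-1)/(d+3)}/\beta^{d-1})$. We quote these tradeoffs as tabulated in [BBB+25].

### 1.2 Our Contribution

**Theorem 1.1.** For every $\delta>0$ there is a constant $C$ such that the following holds. Let $G$ be an $n$-vertex directed graph with integer weights in $[1,W]$, let $\varepsilon\in(0,1)$, and let $6\le\beta\le n$. Then $G$ has a $(\beta,\varepsilon)$-hopset of size

$$
|H|\le\begin{cases}\Psi\cdot n^2\exp\!\Big(-(2-\delta)\sqrt{\ln\beta\cdot\ln(n/\beta)}\Big)&\text{for }\beta\le n^{1/5},\\[4pt] \Psi\cdot(n/\beta)^{3/2+\delta}&\text{for }\beta>n^{1/5},\end{cases}
$$

where $\ln\Psi=C\,(\ln n)^{4/5}\big(\ln\frac{\ln(nW)}{\varepsilon}\big)^{1/5}$.

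We have $\Psi=n^{o(1)}$ whenever $\ln W$ and $1/\varepsilon$ are $n^{o(1)}$.

**Theorem 1.2.** There is a constant $C$ such that the following holds for all integers $s\ge2$ and $\beta\ge1$ with $s^{Cs}\beta^{s+2}\le n$. Some $n$-vertex DAG has no $\beta$-shortcut set with fewer than $s^{-O(s)}\,n^{2-2/(s+2)}/\beta^s$ edges.

This gains a factor $\beta$ over [HP21] in every dimension $d=s+1\ge3$. For $n^{1/5}\le\beta\ll n^{1/4}$, the two theorems place the optimal size between $n^{3/2}/\beta^2$ and $n^{3/2+o(1)}/\beta^{3/2}$.

**Corollary 1.3.** Fix $\varepsilon$ and assume polynomial weights. The following statements hold for hopsets and for shortcut sets.

1. Fix $\alpha\in(0,1)$. The optimal hopbound for size $n^{2-\alpha}$ lies between $n^{b^--o(1)}$ and $n^{b^++o(1)}$, where
$$b^-=\max_{s\ge2}\frac{\alpha-\frac2{s+2}}{s},\qquad b^+=\begin{cases}\frac12\big(1-\sqrt{1-\alpha^2}\big)&\alpha\le4/5,\\ \frac13(2\alpha-1)&\alpha\ge4/5.\end{cases}$$
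Moreover, $b^+<2b^-$.
2. For $\exp(\ln^{0.61}n)\le\beta\le n^{o(1)}$, the optimal size is $n^2/\exp(c\sqrt{\ln n\ln\beta})$ with $2-o(1)\le c\le2\sqrt2+o(1)$.

The table gives the exponent of the hopbound at three sizes.

| Size | Previous lower | New lower | New upper | Previous upper |
|---|---|---|---|---|
| $n^{6/5}$ | 0.100 | 0.150 | 0.200 | 0.267 |
| $n^{3/2}$ | 0.036 | 0.043 | 0.067 | 0.167 |
| $n^{9/5}$ | 0.0053 | 0.0056 | 0.0101 | 0.0667 |

At linear size our bounds give the known exponents $1/4$ and $1/3$. We do not narrow that gap.

**Construction Time.** Our results are existential, and we make no claim about running time.

**Application to Distance Preservers.** Theorem 1.1 and the reduction of [KP22b] give $(1+\varepsilon)$-approximate distance preservers with $n^{1+o(1)}p^{1/3}$ edges for all $p\le n^{6/5}$ demand pairs. For $p=n^{2-\alpha}$ they give $p\cdot n^{O(\alpha^2)}$ edges. See Appendix A.

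**Techniques.** The hopset is built greedily, as in [BRR10, BBB+25]. The analysis is a density increment in the style of Roth [Rot53], driven by random walks that switch between shortest paths. The lower bound uses overlapping unique paths, as in [BH23, VXX24], with edge vectors of many different lengths.

### 1.3 Notation

Write $d(u,v)=\operatorname{dist}_G(u,v)$. A *geodesic* is a subsequence $\pi$ of a shortest path. It has $|\pi|$ vertices, and its *length* is the distance from its first vertex to its last.

A *path system* $\mathcal P$ is a finite multiset of geodesics, which we call its paths. An *incidence* is a pair $(\pi,v)$ with $v\in\pi$. The *size* $\|\mathcal P\|$ is the number of incidences, and the *degree* of $v$ is the number of incidences at $v$. The *mass* of a set of paths is its fraction of the incidences. A *subsystem* replaces each path by some pairwise disjoint subsequences, possibly none.

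For a vertex set $U$, let
$$\operatorname{inc}_{\mathcal P}(U,k)=\sum_{\pi\in\mathcal P:\ |\pi\cap U|\ge k}|\pi\cap U|.$$
Passing to a subsystem cannot increase this quantity.

## 2 Technical Overview

In this section we consider only reachability. We have many paths with $\ell$ vertices each, and we want a few edges that shorten many of them.

**The Bottleneck of Previous Work.** If many vertices lie between the endpoints of a typical path, then one *hub*, joined to and from every vertex, shortens many paths. Otherwise the paths are nearly unique. Nearly unique pairs are rare, because a chain leaves the set of ancestors of a fixed vertex only once. This is one way to see the factor $\ell$ that [KP22a] gains over sampling, and [BBB+25] use a related dichotomy. The argument gains this factor once. We want to gain it repeatedly.

**General Strategy.** We pass to a smaller vertex set $U$ that contains many long pieces of paths, and recurse. We measure the benefit against both the loss of vertices and the loss of length. The main lemma says that if no set $U$ is worth passing to, then there is a good hub. The absence of a good set $U$ is a form of small-set expansion, so it forces random walks along the paths to spread quickly.

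**Contribution 1: Thin Containers.** For a vertex $z$, the *container* $Z(z)$ consists of the ancestors of $z$ from which a short walk is likely to leave the ancestors of $z$. If the walk covers a $1/\lambda$ fraction of a path, then a container holds about a $1/\lambda$ fraction of the vertices. Assuming there is no good hub, we find a scale $\lambda$ at which many paths have long pieces in many containers.

**Contribution 2: Amplification.** Restrict the paths to one container $Z(z)$ and walk along these pieces. The container is thin and holds many pieces, so this walk also spreads. If it leads from a piece to $z'$, then that piece lies in $Z(z')$ as well. Hence the paths lie in more containers than we started with. Repeating this step eventually contradicts the thinness of the containers.

**Remaining Details.** To handle weights, we cut the paths into blocks much shorter than the permitted error and replace reachability by reachability within a radius. Each amplification step uses up a little of the radius. We use only the triangle inequality, so cycles need no separate treatment.

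## 3 Proof of Theorem 1.1

We prove the first bound for all $\beta\le\sqrt n$ and derive the second in Section 3.4.

Fix $\delta\in(0,1/10]$. We obtain the constant $2-4\delta$, which suffices. All constants in this section depend only on $\delta$. Put $\Lambda=\lceil C_0\ln(nW)/\varepsilon\rceil$ for a sufficiently large constant $C_0$. Every added edge $(u,v)$ has weight $d(u,v)$.

### 3.1 Hopset Construction

A set $H$ *links* $(u,v)$ if either $(u,v)\in H$, or $H$ contains $(u,y)$ and $(y,v)$ with $d(u,y)+d(y,v)\le(1+\varepsilon)d(u,v)$. It *skips* an incidence $(\pi,x)$ if it links a vertex strictly before $x$ on $\pi$ to a vertex strictly after $x$. The *star* of $y$ in a vertex set $V'$ consists of all edges of finite weight between $y$ and $V'$, in both directions.

For a sufficiently large constant $C_2$, define
$$\sigma(N,b)=N-(2-4\delta)\sqrt{\bar b\,(N-\bar b)},\quad\text{where }\bar b=\min(b,N/2),$$
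$$b_0=C_2(\ln n)^{3/5}(\ln\Lambda)^{2/5},\qquad D(m,\ell)=\exp\!\Big(\sigma(\ln m,\ln\ell)+2\sqrt{b_0\ln n}+5\Big).$$

**Lemma 3.1 (Progress).** Let $\mathcal P$ be a nonempty path system on a set of $m$ vertices, whose paths have at least $\ell\ge3$ vertices. Then some nonempty set $H$ with $|H|\le2m$ skips at least a fraction $|H|/(m\,D(m,\ell))$ of the incidences.

Given the lemma, the construction is as follows. Fix one shortest path for every reachable pair, and let $\ell=\beta/2$. While some path has at least $\ell$ vertices:

1. Apply Lemma 3.1 to all such paths, and add the resulting set $H'$ to the hopset.
2. On each path, choose disjoint open intervals whose ends are linked by $H'$ and which contain at least half of the skipped vertices. Delete the vertices inside them from that path.

Step 2 is possible because a minimal subfamily of intervals with the same union splits into two families of disjoint intervals.

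Consecutive vertices of a path always remain adjacent in $G$ or linked. At the end, every reachable pair therefore has a path with fewer than $\beta$ edges and stretch at most $1+\varepsilon$. Errors do not compound, since every link is compared with the true distance.

The long paths initially have at most $n^3$ incidences. A round multiplies this number by at most $1-|H'|/(2nD)$, where $D=D(n,\beta/2)$. Thus the hopset has at most $6nD\ln n+2n$ edges. Replacing $\beta/2$ by $\beta$ changes $\sigma$ by $O(\sqrt{\ln n})$, so this is the first bound of Theorem 1.1.

### 3.2 Proof of Lemma 3.1 using the Increment Lemma as a Black Box

**Lemma 3.2 (Increment).** There is a constant $C_1$ such that the following holds. Suppose
$$1\le t\le\sqrt{\ln n},\qquad a=1-\frac{1-\delta}{t},\qquad \Gamma\ge\Lambda^{C_1t^3},\qquad \ell\ge\Gamma^2.$$
Let $\mathcal P$ be a nonempty path system on a set $V'$ of $m$ vertices, whose paths have at least $\ell$ vertices. Put $\Delta=\|\mathcal P\|/m$. Then at least one of the following holds.

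1. Some star in $V'$ skips at least a $\Gamma^{-3t}$ fraction of the incidences.
2. There are $\eta\in[\Gamma^{-3t},1/2]$, $\lambda\in[1,\Gamma^2]$ and $U\subseteq V'$ with $|U|\le\eta m$ such that
$$\operatorname{inc}_{\mathcal P}(U,\ell/\lambda)>\Delta|U|\,(\eta\lambda^{1+t})^a.$$

*Proof of Lemma 3.1.* We use induction on $m$. Let $N=\ln m$ and $b=\ln\ell$. We have $\sigma(N,b)\ge2\delta N$. With $\tau=\sqrt{(N-\bar b)/\bar b}\ge1$, we also have
$$\partial_N\sigma=1-\frac{1-2\delta}{\tau}>0,\qquad \partial_b\sigma=-(1-2\delta)\Big(\tau-\frac1\tau\Big).$$

**Base cases.** On any path $\pi$, at least $(\ell/5)^2$ pairs each skip a third of $\pi$. By averaging, one edge skips an $\ell^2/(75m^2)$ fraction of all incidences. This suffices if $b\ge N/2$. It also suffices if $b\le b_0$, since then $D(m,\ell)\ge e^5m$.

**Inductive step.** Otherwise, apply Lemma 3.2 with $t=\sqrt{(N-b)/b}$ and $\Gamma=\ell^{\delta/20}$. Since $b>b_0$ and $t\le\sqrt{\ln n/b_0}$, its hypotheses hold when $C_2$ is large.

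In outcome 1 we use the star. This works because $tb\le N/2$ gives $2\Gamma^{3t}\le 2e^{2\delta N}\le D(m,\ell)$.

In outcome 2, put $x=\ln(1/\eta)$ and $y=\ln\lambda$. Then $x\le\frac{3\delta}{20}(N-b)$ and $y\le\frac{\delta}{10}b$. Along the segment from $(N,b)$ to $(N-x,b-y)$, the ratio $\tau/t$ stays within $1\pm\delta/4$. On this segment, therefore,
$$\partial_N\sigma\ge a,\qquad -\partial_b\sigma\le t-\frac1t+\frac\delta2\le a(1+t).$$
Integrating, and using that $D$ increases in its first argument, we get
$$D(|U|,\ell/\lambda)\le D(\eta m,\ell/\lambda)\le D(m,\ell)\,(\eta\lambda^{1+t})^a.$$

Apply the induction hypothesis to those sequences $\pi\cap U$ that have at least $\ell/\lambda\ge3$ vertices. The number of incidences skipped by the resulting set $H$ is at least
$$\frac{|H|\operatorname{inc}_{\mathcal P}(U,\ell/\lambda)}{|U|\,D(|U|,\ell/\lambda)}\ \ge\ \frac{|H|\,\|\mathcal P\|}{m\,D(m,\ell)}.\qquad\blacksquare$$

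### 3.3 Proof of the Increment Lemma

Suppose both outcomes fail. Then for every subsystem $\mathcal Q$ of $\mathcal P$, all $\eta,\lambda$ in the stated ranges, and all $|U|\le\eta m$,
$$\operatorname{inc}_{\mathcal Q}(U,\ell/\lambda)\le\Delta|U|\,(\eta\lambda^{1+t})^a.\tag{1}$$

Note that $a\ge\delta$. We write $X\lesssim Y$ for $X\le\Lambda^{O(t^2)}Y$. These implicit constants do not depend on $C_1$. We take $C_1$ so large that every hidden factor is at most $\lambda^{\delta^2/100}$ whenever $\lambda\ge\Gamma^{1/(4t)}$.

#### 3.3.1 Preprocessing

Call a system *regular* if its nonzero degrees are within a factor $8$ of each other.

**Claim 3.1.** Consider a system of size $X>0$ on at most $m'\le n$ vertices, whose paths have at least $k'$ vertices. It has a regular subsystem of size at least $X/\Lambda$, with nonzero degrees at least $X/(8m')$, whose paths have at least $k'/\Lambda$ vertices.

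*Proof.* Discard the vertices of degree below $X/(2m')$. The other degrees fall into at most $\Lambda/16$ dyadic classes. Keep the class $[\Delta'/2,\Delta')$ with the most incidences. It has $X'\ge8X/\Lambda$ of them, and $\Delta'\ge X/m'$.

Now repeatedly delete vertices of degree below $\Delta'/8$ and paths with fewer than $k'/\Lambda$ vertices. The first kind of deletion loses at most $X'/4$ incidences in total. The second loses at most $X/\Lambda\le X'/8$. ∎

Put $R=\Lambda^4$. We prepare the system in four steps.

1. Cut every path into consecutive *pieces* with between $\ell$ and $3\ell$ vertices. Keep the pieces whose length lies in the dyadic range $[L,2L)$ of largest mass. This mass is at least $16/\Lambda$.
2. Cut the interior of each piece into consecutive *blocks* of $\lfloor\ell/\Lambda^7\rfloor$ vertices, dropping the remainder.
3. Discard the blocks of length more than $\varepsilon L/R$. A piece has at most $2R/\varepsilon\le2\Lambda^5$ of these, so at least half of its vertices survive.
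4. Apply Claim 3.1, and rescale distances so that $\varepsilon L/R=1$.

The result is a regular system $\mathcal P_0$ on a vertex set $V_0$. Its size is at least $\|\mathcal P\|/\Lambda^2$, and its degrees are at least $\Delta/\Lambda$. Each of its paths has length at most $1$, and has between $k:=\ell/\Lambda^9$ and $\ell$ vertices.

Call $y$ a *hub* of $\pi\in\mathcal P_0$ if $d(\operatorname{first}(\pi),y)+d(y,\operatorname{last}(\pi))\le R$. A detour through a hub adds at most $R=\varepsilon L$ to the piece containing $\pi$. So the star of $y$ links the ends of that piece and skips all of $\pi$. Since outcome 1 fails,
$$\text{every vertex is a hub of a set of paths of mass at most }\Lambda^2\Gamma^{-3t}.\tag{2}$$

#### 3.3.2 Random Walks

Let $\mathcal Q$ be a subsystem of $\mathcal P_0$ whose paths have more than $g$ vertices. A *$g$-step* from $v$ chooses a uniformly random incidence $(\pi,v)$ at $v$ and a uniformly random $i\in\{1,\dots,g\}$. It then moves $i$ positions forward on $\pi$, cyclically. The step *wraps* if it passes the end of $\pi$. A *$g$-walk* consists of $\Lambda$ steps. Backward steps and walks are defined symmetrically.

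Let $\mu$ be the distribution proportional to degree. Cyclic shifts permute the incidences, so $\mu$ is stationary and the backward walk is the time reversal of the forward walk. A forward walk from $x$ to $y$ that does not wrap has $d(x,y)\le\Lambda$. If all paths have at least $k'$ vertices, a walk started from $\mu$ wraps with probability at most $\Lambda g/k'$.

The first claim says that a walk rarely changes its distance to a fixed vertex.

**Claim 3.2.** Let $X$ and $Y$ be the two ends of at most $2\Lambda$ consecutive $g$-steps in $\mathcal P_0$, with $X\sim\mu$. Fix $z$, and let $\varphi$ be either $\min(d(\cdot,z),R)$ or $\min(d(z,\cdot),R)$. Then
$$\Pr\big[\,|\varphi(X)-\varphi(Y)|\ge1\,\big]\le\Lambda^{15}g/\ell.$$

*Proof.* Fix a path and a shift $i\le g$. Exactly $i$ starting positions wrap, and the distances travelled from the other positions sum to at most $i$. Hence $\mathbb E\min(d(X,Y),R)\le2\Lambda g(1+R)/k$.

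The difference $\varphi(X)-\varphi(Y)$ has mean zero. By the triangle inequality, either its positive part or its negative part is always at most $\min(d(X,Y),R)$. So its expected absolute value is at most $4\Lambda g(1+R)/k$, and Markov's inequality applies. ∎

The second claim is a version of the principle that small-set expansion implies spreading (compare [LS90]).

**Claim 3.3.** Let $\mathcal Q$ be regular, with nonzero degrees at least $\xi\Delta$. Let $\lambda'=\Lambda^{13}\ell/g\le\Gamma^2$, and let $\eta\in[\Gamma^{-3t},1/2]$ satisfy
$$(\eta\lambda'^{\,1+t})^a\le\xi\Lambda^{-13}.$$
Consider a forward or backward $g$-walk from any vertex of $\mathcal Q$. After discarding probability mass at most $\Lambda^{-4}$, every endpoint has probability at most $\Lambda^7/(\eta m)$.

*Proof.* Put $\gamma=\Lambda^{-6}$, and let $U$ be a set of at most $\eta m$ vertices of $\mathcal Q$. By (1), at most a $\Lambda^{-13}$ fraction of the incidences in $U$ lie on paths with at least $g/\Lambda^{13}$ vertices in $U$. From any other incidence, a step stays in $U$ with probability at most $\Lambda^{-13}$. Thus a stationary step starts and ends in $U$ with probability at most $\gamma^2\mu(U)$.

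Let $M^*=3/(\gamma\eta m\,\mu_{\min})$. Suppose a sub-probability measure has density $f\le M$ relative to $\mu$, where $M\ge M^*$. Let $f'$ be its density after one step, and set
$$S=\{f>\gamma M\},\qquad T=\{f'>M/2\}.$$
Then $\mu(S\cup T)\le3/(\gamma M)$, so $|S\cup T|\le\eta m$.

The mass arriving in $T$ from outside $S$ is at most $\gamma M\mu(T)\le2\gamma$. The mass arriving from $S$ is at most $M\gamma^2\mu(S\cup T)\le3\gamma$. Discarding the mass in $T$ therefore halves the density bound at cost at most $5\gamma$.

We start with $M=1/\mu_{\min}$, so the bound falls below $M^*$ within $\Lambda$ steps. Further steps cannot increase the maximum density. Finally, $M^*\mu_{\max}\le24/(\gamma\eta m)$ by regularity. ∎

We use the following scales. Let $g_j=2^j\lceil\ell/\Gamma\rceil$ and $\lambda_j=\ell/g_j$ for $0\le j\le J$, where $J$ is the last index with $\lambda_J\ge\Gamma^{1/(4t)}$. Then $1\le J\le\Lambda$. A *scale-$j$ walk* is a $g_j$-walk in $\mathcal P_0$.

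Apply Claim 3.3 with $\xi=1/\Lambda$ and $\eta=(\Lambda^{13}\lambda_j)^{-(1+t)}\Lambda^{-14/a}$. After discarding mass at most $\Lambda^{-4}$, the endpoint probabilities $P_j(x,y)$ of a scale-$j$ walk from $x$ satisfy
$$P_j(x,y)\lesssim\lambda_j^{1+t}/m.\tag{3}$$
The same holds for backward walks.

Starting from a random vertex of a given path gains almost another factor $\lambda_j$. Put
$$\omega_{j,\pi}(z)=\frac1{|\pi|}\sum_{x\in\pi}P_j(x,z),$$
and call $z$ *heavy* for $\pi$ at scale $j$ if $\omega_{j,\pi}(z)>\lambda_j^{t+\delta/8}/m$.

**Claim 3.4.** At every scale $j$,
$$\sum_{\pi\in\mathcal P_0}\frac{|\pi|}{\|\mathcal P_0\|}\sum_{z\text{ heavy for }\pi}\omega_{j,\pi}(z)\le\Lambda^{-4}.$$

*Proof.* Let $M=\lambda_j^{t+\delta/8}$. For $\kappa=M,2M,4M,\dots$, put
$$U_{z,\kappa}=\{x:\kappa/2<mP_j(x,z)\le\kappa\}.$$
At most $\Lambda$ values of $\kappa$ occur, and (3) gives $\kappa\lesssim\lambda_j^{1+t}$. Stationarity and regularity give $\sum_xP_j(x,z)\le8$, so $|U_{z,\kappa}|\le16m/\kappa$.

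If $z$ is heavy for $\pi$, then entries of size at most $M/(2m)$ contribute at most half of $\omega_{j,\pi}(z)$. So for some $\kappa$,
$$|\pi|\,\omega_{j,\pi}(z)\le\frac{2\Lambda\kappa}{m}\,|\pi\cap U_{z,\kappa}|.$$
In particular, $|\pi\cap U_{z,\kappa}|\ge\ell M/(\Lambda^{11}\kappa)$.

Apply (1) with $\eta=16/\kappa$ and $\lambda=\Lambda^{11}\kappa/M$, both of which are in range. The sum in the claim is at most
$$\frac1{\|\mathcal P_0\|}\sum_{z,\kappa}\frac{2\Lambda\kappa}{m}\cdot\Delta\cdot\frac{16m}{\kappa}\left(\frac{16}{\kappa}\Big(\frac{\Lambda^{11}\kappa}{M}\Big)^{1+t}\right)^{a}\ \lesssim\ \max_\kappa\Big(\frac{\kappa^t}{M^{1+t}}\Big)^a\ \lesssim\ \lambda_j^{-\delta^2/8}.$$
By the choice of $C_1$, this is at most $\Lambda^{-4}$. ∎

#### 3.3.3 Thin Containers

Let $e_i=t+\delta/4-i\delta/2$, and let $K$ be the first index with $e_K\le1-\delta/4$. Then $e_K>1/2$, $K=O(t)$ and $K+2\le\Lambda$. Put $r=2\Lambda$ and $k_i=\ell/\Lambda^{11+2i}$.

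**Definition 3.1 (Containers and Rich Paths).** Let $z\in V_0$, $0\le i\le K$ and $1\le j\le J$. The *container* $Z_i^j(z)$ consists of the vertices $x\in V_0$ such that

- $d(x,z)\le r$, and
- with probability at least $1/2$, a scale-$j$ walk from $x$ ends at a vertex $y$ with $d(y,z)>(K+2-i)r$.

A path $\pi\in\mathcal P_0$ is *$i$-rich at scale $j$* if at least $\lambda_j^{-e_i}m$ vertices $z$ satisfy $|\pi\cap Z_i^j(z)|\ge k_i$.

Claim 3.2 and regularity give
$$\mu(Z_i^j(z))\lesssim1/\lambda_j,\qquad|Z_i^j(z)|\lesssim m/\lambda_j.\tag{4}$$

**Claim 3.5.** At some scale $j$, the $0$-rich paths have mass at least $\Lambda^{-4}$.

*Proof.* Say that $z$ *serves* $\pi$ at scale $j$ if $|\pi\cap Z_0^j(z)|\ge k_0$.

**Finding a small shell.** Call a vertex *tame* if, at every scale, the forward walk from it wraps with probability at most $1/8$. The other vertices have $\mu$-measure at most $\sum_j8\Lambda g_j/k\le1/400$.

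Choose a uniformly random incidence $(\pi,v)$ of $\mathcal P_0$. Let $v^-$ and $v^+$ be the endpoints of independent backward and forward scale-$0$ walks from $v$. Define the *shell*
$$S=\{y\in V_0:\ d(y,v^+)\le R/4,\ \ d(y,v^-)\ge R/2\}.$$
The pair $(v^-,v^+)$ is distributed as the two ends of $2\Lambda$ stationary steps, so Claim 3.2 gives $\mathbb E|S|\lesssim m/\Gamma$. By (2) and (3), the probability that $v^-$ is a hub of $\pi$ is at most $\Lambda^{-4}+\Lambda^{O(t^2)}\Gamma^{1+t-3t}\le1/10$.

Hence all of the following hold together with probability at least $1/3$:

- neither walk wraps, and $v^-$ is not a hub of $\pi$;
- $|S|\le m/\Gamma^{3/4}$;
- at least half of the vertices of $\pi$ lie at or before $v$;
- at most a quarter of the vertices of $\pi$ are not tame.

Fix such an outcome.

**Finding the scale at which walks leave.** Let $w=(K+2)r$ and $B_j=\{y:d(y,v^+)\le jw\}$. Note that $Jw\le R/4$.

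Let $x$ be a tame vertex at or before $v$ on $\pi$. We have $d(v^-,\operatorname{last}(\pi))\le\Lambda+1$, and $v^-$ is not a hub, so $d(x,v^-)>R-\Lambda-2$. Thus a walk from $x$ that does not wrap and ends in $B_J$ must end in $S$.

Since $\lambda_J^{1+t}\lesssim\Gamma^{1/2}$, inequality (3) shows that a scale-$J$ walk from $x$ ends in $S$ with probability at most $1/8$. So there is a least $j(x)\in\{1,\dots,J\}$ such that the scale-$j(x)$ walk from $x$ ends outside $B_{j(x)}$ with probability at least $1/2$.

Some set $X$ of at least $|\pi|/(4\Lambda)$ such vertices shares one value $j=j(x)$. There are two cases.

- *Case $j=1$.* Every $x\in X$ has $d(x,v^+)\le1+\Lambda\le r$, so $X\subseteq Z_0^1(v^+)$. Hence $v^+$ serves $\pi$ at scale $1$.
- *Case $j\ge2$.* Take $x'$ in the later half of $X$. By minimality of $j$ and tameness, with probability at least $3/8$ the scale-$(j-1)$ walk from $x'$ does not wrap and ends at some $z\in B_{j-1}$. Every $x$ in the earlier half of $X$ then has $d(x,z)\le r$. Every $y\notin B_j$ has $d(y,z)\ge d(y,v^+)-d(z,v^+)>w$. So the earlier half of $X$ lies in $Z_0^j(z)$, and $z$ serves $\pi$ at scale $j$.

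**Counting the vertices that serve a path.** Some value $j$ arises with probability at least $1/(3\Lambda)$. Fix it. Choose a uniformly random incidence $(\pi,x')$, and let $z$ be the endpoint of a scale-$(j-1)$ walk from $x'$. In either case, $z$ serves $\pi$ at scale $j$ with probability at least
$$\frac1{3\Lambda}\cdot\frac1{8\Lambda}\cdot\frac38\ge\Lambda^{-3}.$$

Remove the mass discarded in (3), and the pairs that are heavy at scale $j-1$. By Claim 3.4, probability at least $\Lambda^{-3}/2$ remains. So for a set of paths $\pi$ of mass at least $\Lambda^{-3}/4$, the vertices that serve $\pi$ and are not heavy have total $\omega_{j-1,\pi}$-weight at least $\Lambda^{-3}/4$. The number of vertices serving such a path is at least
$$\frac{m}{4\Lambda^3(2\lambda_j)^{t+\delta/8}}\ge\lambda_j^{-e_0}m.\qquad\blacksquare$$

#### 3.3.4 Amplification

Fix the scale $j$ from Claim 3.5, and write $\lambda=\lambda_j$ and $Z_i=Z_i^j$.

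**Claim 3.6.** For $0\le i<K$, the set $\mathcal A$ of paths that are $i$-rich but not $(i+1)$-rich has mass less than $\lambda^{-\delta/8}$.

*Proof.* Suppose not. For each $z$, form the system of sequences $\pi\cap Z_i(z)$, where $\pi\in\mathcal A$ and $|\pi\cap Z_i(z)|\ge k_i$. By averaging, for some $z$ this system has size $\gtrsim\lambda^{-e_i-\delta/8}\Delta m$.

By (4), the system lives on $\lesssim m/\lambda$ vertices. Claim 3.1 therefore gives a regular subsystem $\mathcal Q$ whose paths have at least $k_i/\Lambda$ vertices and whose nonzero degrees are at least $\xi\Delta$, where
$$\xi\gtrsim\lambda^{1-e_i-\delta/8}.$$

We apply Claim 3.3 to $\mathcal Q$ with $g=\lfloor k_i/\Lambda^3\rfloor$ and $\eta=\Lambda^8\lambda^{-e_{i+1}}$. Here $\lambda'=\Lambda^{O(t)}$, and $\eta$ is in range because $1/2<e_{i+1}<t$. We have $(\eta\lambda'^{\,1+t})^a\lesssim\lambda^{-ae_{i+1}}$. So the hypothesis of Claim 3.3 follows from
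$$ae_{i+1}-(e_i-1)=1-(1-a)e_i-\frac{a\delta}2\ \ge\ \frac{3\delta}4-\frac\delta2=\frac\delta4.$$
After discarding mass $\Lambda^{-4}$, each endpoint of a $g$-walk in $\mathcal Q$ thus has probability at most $\lambda^{e_{i+1}}/(\Lambda m)$.

A stationary $g$-walk in $\mathcal Q$ wraps with probability at most $1/\Lambda$. Hence there are a path $\pi'\in\mathcal Q$ and a vertex $v$ in its later half such that the walk from $v$ wraps with probability at most $1/4$. The walks from $v$ that do not wrap reach at least $\lambda^{-e_{i+1}}m$ distinct vertices $z'$.

Fix such a $z'$, and let $x$ be at or before $v$ on $\pi'$. Then $d(x,z')\le1+\Lambda\le r$. Both $x$ and $z'$ lie in $Z_i(z)$. In particular $d(z',z)\le r$, so
$$d(y,z)>(K+2-i)r\quad\Longrightarrow\quad d(y,z')>(K+1-i)r.$$
Therefore $x\in Z_{i+1}(z')$.

There are at least $k_i/(2\Lambda)\ge k_{i+1}$ such vertices $x$. So the path of $\mathcal A$ that contains $\pi'$ is $(i+1)$-rich, a contradiction. ∎

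We can now finish the proof. By (4),
$$\sum_z\sum_{\pi\in\mathcal P_0}|\pi\cap Z_K(z)|\lesssim m\|\mathcal P_0\|/\lambda.$$
A $K$-rich path $\pi$ contributes $\gtrsim\lambda^{-e_K}m|\pi|$ to this sum. So the $K$-rich paths have mass $\lesssim\lambda^{e_K-1}\le\lambda^{-\delta/4}$.

Together with Claim 3.6, this shows that the $0$-rich paths have mass at most $(K+1)\lambda^{-\delta/8}<\Lambda^{-4}$. That contradicts Claim 3.5 and proves Lemma 3.2. ∎

### 3.4 The $\beta>n^{1/5}$ Regime

We use the subsampling reduction of [KP22a]. Put
$$x=(n/\beta)^{1/4}<\beta,\qquad \rho=\max\big(1,\lfloor\beta/(8x)\rfloor\big),\qquad \beta'=\max(6,x).$$
Then $n/\rho\le16x^5$. Random sampling gives a set $V'$ of $O(x^5\ln n)$ vertices that meets every run of $\rho$ consecutive vertices on each fixed shortest path. If $\rho=1$, take $V'=V$.

Form a graph $G'$ on $V'$. It has an edge $(u,v)$ of weight $d(u,v)$ whenever some shortest $uv$-path has at most $\rho$ edges. Then $G'$ preserves the distances between vertices of $V'$.

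A $(\beta',\varepsilon)$-hopset of $G'$ is a $(\beta,\varepsilon)$-hopset of $G$. This is immediate if $\rho=1$. Otherwise, walking to the first sampled vertex, using the hopset, and walking on from the last sampled vertex takes at most $\rho(\beta'+2)\le\beta$ edges.

Pad $G'$ with isolated vertices so that it has at least $36x^5$ vertices. The first bound, which we proved for all hopbounds up to the square root of the number of vertices, now gives size at most
$$\Psi\cdot x^{10}\exp\big(-(2-\delta)\sqrt{\ln x\cdot4\ln x}\big)=\Psi\cdot x^{6+2\delta}\le\Psi\cdot(n/\beta)^{3/2+\delta}.$$
Here we have enlarged the constant in $\Psi$. This completes the proof of Theorem 1.1. ∎

## 4 Proof of Theorem 1.2 and Corollary 1.3

We build a layered graph in $\mathbb Z^{s+1}$ in which each critical path minimizes a linear functional. The edge vectors lie above a paraboloid, and we count extreme points through small caps, as in [BL98]. Rare layers use much longer vectors. They add little to the number of vertices, but they ensure that few critical paths share a long subpath.

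### 4.1 Graph Construction

Let $\ell=2\beta$, let $B\ge200$ be a parameter, and let $p$ be a prime that is sufficiently large in terms of $s$, $\ell$ and $B$. Choose a uniformly random linear map $h:\mathbb Z^{s+1}\to\mathbb F_p$ and independent uniform values $c,c_0,c_1,\dots\in\mathbb F_p$.

For $0\le j\le\log_2\ell$, put $R_j=(Bp)^{1/(s+1)}2^{3j/4}$ and
$$A_j=\big\{(x,y)\in\mathbb Z^s\times\mathbb Z:\ x\in[0,2R_j]^s,\ \ |x|^2/R_j\le y\le5sR_j,\ \ h(x,y)=c_j\big\}.$$
Let $2^{\nu(i)}$ be the largest power of $2$ dividing $i$. Then $\sum_{i=1}^{\ell}R_{\nu(i)}\le7\ell R_0$. Put $M=\lceil35s\ell R_0\rceil$.

The graph has layers $0,\dots,\ell$. Layer $i$ consists of the integer points of $[0,2M)^{s+1}$ with hash $c+c_{\nu(1)}+\dots+c_{\nu(i)}$. A vertex $u$ in layer $i-1$ has an edge to $v$ in layer $i$ if $v-u\in A_{\nu(i)}$. Let $X_0$ be the set of vertices of layer $0$ that lie in $[0,M)^{s+1}$.

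Since $2M<p$, the events that distinct points of one of these boxes have the required hash are pairwise independent, each with probability $1/p$. By the inequalities of Markov and Chebyshev, with probability at least $0.7$ the graph has at most $s^{O(s)}B\ell^{s+2}$ vertices and $|X_0|\ge B\ell^{s+1}$.

Choose $B=n/(s^{C's}\ell^{s+2})$, with $C'$ large enough that there are at most $n$ vertices, and pad with isolated vertices. The hypothesis of the theorem ensures $B\ge200$.

### 4.2 Critical Paths

For $\theta\in[0,1]^s$, define the *cost* of $(x,y)\in A_j$ as
$$y-2\langle\theta,x\rangle+R_j|\theta|^2=\Big(y-\frac{|x|^2}{R_j}\Big)+\frac{|x-R_j\theta|^2}{R_j}.$$
Define $\rho_j\le1$ by $\rho_j^{s+2}=200\cdot2^{-j(3s+2)/4}/B$. Call $\theta$ *good* if every $A_j$ has a unique vector of minimum cost, and that cost is at most $(s+1)\rho_j^2R_j$.

**Claim 4.1.** With probability at least $0.8$, the good directions have measure at least $1/2$.

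*Proof.* Fix $\theta$ and $j$. Consider the integer points with
$$x\in R_j\theta+[0,\rho_jR_j]^s,\qquad 0\le y-|x|^2/R_j\le\rho_j^2R_j.$$
They satisfy the inequalities defining $A_j$, and they meet the cost bound. For large $p$ there are at least $\rho_j^{s+2}R_j^{s+1}/2$ of them, so the expected number with hash $c_j$ is at least $100\cdot2^{j/4}$.

By Chebyshev's inequality, none has this hash with probability at most $2^{-j/4}/100$. These probabilities sum to less than $0.07$. Ties occur only on a set of directions of measure zero, so Markov's inequality gives the claim. ∎

Fix an outcome that satisfies Claim 4.1 and the bounds of Section 4.1. A source in $X_0$ and a good $\theta$ define a *critical path*, which takes the minimum-cost vector at every step. By the choice of $M$, it stays inside the graph.

The cost in each layer is the same linear functional plus a constant. Any other path with the same endpoints would therefore have the same total cost, which is impossible because each minimizer is unique. So every subpath of a critical path is the only path between its endpoints.

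### 4.3 Size Analysis

Choose a critical path by picking the source and the good direction uniformly at random.

If a given $(x,y)\in A_j$ is the minimizer for a good $\theta$, then $|\theta-x/R_j|\le\sqrt{s+1}\,\rho_j$. This has probability at most
$$2\big(2\sqrt{s+1}\,\rho_j\big)^s\le s^{O(s)}B^{-s/(s+2)}\,2^{-j},$$
where we used that $s(3s+2)\ge4(s+2)$ for $s\ge2$.

Consider a shortcut that spans $g$ steps. One of these steps $i$ has $2^{\nu(i)}>g/2$. All critical paths through both ends of the shortcut use the same vector at step $i$. Moreover, for each $\theta$, at most one source leads to the tail of the shortcut. So the random critical path contains both ends with probability at most $s^{O(s)}B^{-s/(s+2)}/(g|X_0|)$.

By uniqueness, a shortcut helps a critical path only if both of its ends lie on that path, and it then saves fewer than $g$ edges. A $\beta$-shortcut set $H$ must save $\ell/2$ edges on every critical path. Taking expectations,
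$$|H|\ge s^{-O(s)}\,\ell\,|X_0|\,B^{s/(s+2)}\ge s^{-O(s)}\,\frac{n^{2-2/(s+2)}}{\beta^s}.$$
This proves Theorem 1.2. ∎

### 4.4 Comparing the Bounds

We now prove Corollary 1.3. The formulas for $b^+$ and $b^-$ come from solving the two theorems for $\beta$. Theorem 1.2 applies because $\alpha<1$ gives $(\alpha-\frac2{s+2})/s<\frac1{s+2}$.

If $\alpha\ge4/5$, then $s=2$ gives $b^+\le\frac43b^-$. Otherwise take $s+2=\lfloor4/\alpha\rfloor$ and put $y=\alpha(s+2)-2\in[2-\alpha,2]$. Then
$$\frac{\alpha^2}{b^-}\le y+4-2\alpha+\frac{4-4\alpha}{y}\le8-3\alpha<4+4\sqrt{1-\alpha^2}=\frac{2\alpha^2}{b^+}.$$
This proves part 1.

In part 2 we have $\ln\Psi=o(\sqrt{\ln n\ln\beta})$, which gives the upper bound. For the lower bound, take $s+2=\lceil\sqrt{2\ln n/\ln\beta}\,\rceil$ in Theorem 1.2. ∎

## Appendix A: Implications for Distance Preservers

A $(1+\varepsilon)$-approximate distance preserver for $p$ demand pairs is a subgraph that preserves their distances within a factor $1+\varepsilon$. For $p\ge n$, the best previous bound in directed graphs is $\tilde O(n^{2/3}p^{2/3})$ [KP22b, BW23]. The following theorem improves it polynomially for every $p=n^{2-\alpha}$ with $0<\alpha<1$.

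**Theorem A.1.** Fix $\varepsilon>0$ and assume polynomial positive integer weights. Any $p\le n^{6/5}$ demand pairs have a $(1+\varepsilon)$-approximate distance preserver with $n^{1+o(1)}p^{1/3}$ edges. For fixed $0<\alpha\le4/5$, any $p=n^{2-\alpha}$ demand pairs have one with $p\cdot n^{(1-\sqrt{1-\alpha^2})/2+o(1)}$ edges.

*Proof.* We follow the reduction of [KP22b]. Define
$$f(x)=\begin{cases}1-2x/3&0\le x\le6/5,\\ \frac12\big(1-\sqrt{1-(2-x)^2}\big)&6/5\le x<2.\end{cases}$$
Theorem 1.1 gives hopsets of size $n^{x+o(1)}$ and hopbound $n^{f(x)}$. Since $f'\ge-2/3$, the function $x+f(x)$ is increasing.

Write $p=n^x$, fix a large integer $q$, and put $x_i=ix/q$. Choose $\varepsilon'$ with $(1+\varepsilon')^{q+1}\le1+\varepsilon$. Let $H_0=\emptyset$. For $1\le i\le q$, let $H_i$ be an $(n^{f(x_i)},\varepsilon')$-hopset of size $n^{x_i+o(1)}$. Let $H_{q+1}$ be the set of demand pairs.

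For each $0\le i\le q$ and each pair in $H_{i+1}$, take a $(1+\varepsilon')$-approximate path in $G\cup H_i$ with at most $n^{f(x_i)}$ edges. Keep those of its edges that belong to $G$. By induction on $i$, the kept edges approximate the distance of every pair in $H_{i+1}$ within a factor $(1+\varepsilon')^{i+1}$.

The number of kept edges is at most
$$\sum_{i=0}^q|H_{i+1}|\,n^{f(x_i)}\le n^{x+f(x)+2/q+o(1)}.$$
Since $q$ is arbitrary, the theorem follows. ∎
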